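\documentclass[a4paper,11pt,parskip]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\liea}{\mathfrak{a}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\g}[2]{\langle #1,#2\rangle}

\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Theorem}[Def]{Theorem}
\theoremstyle{definition}
\newtheorem{Remarks}[Def]{Remarks}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{Positive intermediate Ricci curvature \\ below the rank \\ on products of 2-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.}
The maximal flat tori of a compact Riemannian symmetric space of rank $m$ prevent its metric from
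having positive $(m-1)$-th intermediate Ricci curvature. In this article I show that on
the product of $m\geq 3$ two-dimensional spheres, this obstruction can be removed by an explicit,
arbitrarily small deformation of the product metric. In particular, $S^2\times S^2\times S^2$ carries a
metric with $\Ric_2>0$, the strongest of the intermediate conditions short of positive sectional curvature.

\textbf{MS classification numbers:} 53C20 (Primary); 53C21, 53C35

\section{Introduction}
\label{Se:intro}

Between positive sectional curvature and positive Ricci curvature lies a scale of intermediate
conditions. A Riemannian manifold has \emph{positive $k$-th intermediate Ricci curvature},
$\Ric_k>0$, if
$$ \sec(v_0,v_1)+\dots+\sec(v_0,v_k)>0 $$
holds for all orthonormal tangent vectors $v_0,\dots,v_k$. For $k=1$ this is positive sectional
curvature, and the condition becomes weaker as $k$ grows.

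On a compact Riemannian symmetric space, the rank $m$ marks a natural threshold on this scale. The
space contains totally geodesic $m$-dimensional tori. Since a torus has no metric of positive Ricci
curvature, no metric for which even one of these tori stays totally geodesic can have $\Ric_{m-1}>0$.
One is thus led to ask whether a symmetric space can carry any metric with $\Ric_k>0$ for some $k$ smaller than
its rank. For rank $2$ this is the question posed by the conjecture of \textsc{Hopf} on $S^2\times S^2$
and by its generalization to symmetric spaces, see \cite{DN}.

For the symmetric metrics, the least possible $k$ has been determined by \textsc{Amann}, \textsc{Quast} and
\textsc{Zarei}, and by \textsc{Dom\'inguez-V\'azquez}, \textsc{Gonz\'alez-\'Alvaro} and \textsc{Mouill\'e}. It is at
least $2m-1$, with equality for $(S^2)^m$, see \cite{DGM}, Section~1.1.
\textsc{Wilking} observed that $S^2\times S^2$, $S^2\times S^3$ and $S^3\times S^3$ have metrics with $\Ric_2>0$
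(see \cite{DGM}), and \textsc{DeVito}, \textsc{Dom\'inguez-V\'azquez}, \textsc{Gonz\'alez-\'Alvaro} and
\textsc{Rodr\'iguez-V\'azquez} found such metrics on $S^6\times S^7$, $S^7\times S^7$ and quotients of these
spaces \cite{DDGR}. In 2026 the threshold was crossed in rank $2$: \textsc{Brendle} and \textsc{Hung} constructed a
metric of positive sectional curvature on $S^2\times S^2$, and \textsc{Guo}, \textsc{Fang} and \textsc{Lu} did so on
$S^2\times S^3$ and $S^3\times S^3$ (see the account in the introduction of \cite{S67}). Further products of two
rank one spaces have followed, see \cite{S67}, \cite{Subm} and \cite{S4CP3}. To my knowledge, the question has
remained open in every rank $m\geq 3$, and no symmetric space of such a rank was known to admit $\Ric_2>0$.

The present paper answers the question in all these ranks: \emph{For every $m\geq 3$, the product $(S^2)^m$
has metrics with $\Ric_{m-1}>0$ arbitrarily close to the product metric. In particular,
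$S^2\times S^2\times S^2$ has a metric with $\Ric_2>0$.} This is Theorem~\ref{T:main} below. Whether a symmetric space of
rank $\geq 3$ can have positive sectional curvature is not decided here.

The metrics are obtained as quotients of metrics on $\SO(3)^m$, and are described by their inverses. Section~\ref{Se:curv}
provides a curvature formula suited to this description. It is a variant of the formulas of
\textsc{P\"uttmann} \cite{Pu} and of \textsc{Micheli}, \textsc{Michor} and \textsc{Mumford} \cite{MMM}. For invariant
metrics, the expansion of the curvature along a linear path of inverse metrics is due to \textsc{Huizenga} and
\textsc{Tapp} \cite{HT}.

The deformation then has two steps. In Section~\ref{Se:couple} we couple the angular momenta of all the factors
by means of the Cauchy matrix $(1/(i+j))$. This takes the place of the diagonal Cheeger deformation, which
\textsc{M\"uter} studied for two factors \cite{Mu}. The coupling comes from the theory of
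integrable systems: it is a combination of the Hamiltonians of \textsc{Gaudin} \cite{Ga}, with coefficients
like those of the rigid body of \textsc{Manakov} \cite{Ma}. On the flat planes of the product metric, the leading term
of the new curvature turns out to be a sum of squares. In Section~\ref{Se:locate} we use Gaudin's Lax vector to show
that, as far as $\Ric_{m-1}$ is concerned, this leaves only a two-parameter family of flat $m$-tori to be dealt with.

In Section~\ref{Se:bend} we perturb the metric a second time, in such a way that these tori remain intrinsically flat
to leading order but acquire a second fundamental form. The Gauss equation then yields positive curvature of second order.
The idea of gaining curvature along flat tori from the Gauss equation also occurs in the work on two factors
mentioned above, in particular in that of Guo, Fang and Lu. The interaction of the two steps would by itself outweigh this gain,
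and we cancel its harmful part by an explicit correction term. The estimates are put together in Section~\ref{Se:main}.

\section{Expressing the curvature by the inverse metric}
\label{Se:curv}

We fix $m\geq 3$ and put $M:=(S^2)^m$ and $G:=\SO(3)^m$, where $S^2\subset\R^3$ is the unit sphere. We identify the
Lie algebra of $G$ with $\lieg:=(\R^3)^m$, so that $[Y,Z]_i=Y_i\times Z_i$. The standard inner products of
$\R^3$ and of $\lieg$ are both denoted by $\g{\cdot}{\cdot}$. For a symmetric endomorphism $\varphi$ of $\lieg$ we
write $\varphi(Y,Z):=\g{\varphi Y}{Z}$.

We fix $o\in S^2$. The map $G\to M,\ g\mapsto x=(g_1o,\dots,g_mo)$ is the quotient by the right action of a torus
$\SO(2)^m$, and we regard functions on $M$ as functions on $G$. We trivialize $TG$ by the right-invariant vector
fields, and denote by $\partial_\xi$ the derivative in the direction $\xi\in\lieg$. For constant $\xi,\xi'$ we then have
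\begin{equation}
\label{eq:partial}
\partial_\xi x_i=\xi_i\times x_i \qquad\text{and}\qquad
\partial_\xi\partial_{\xi'}-\partial_{\xi'}\partial_\xi=-\partial_{[\xi,\xi']}\;.
\end{equation}
For a function $f$, we define the $\lieg$-valued function $Df$ by $\g{Df}{\xi}=\partial_\xi f$.

Let $\Phi$ be a smooth map from $M$ to the positive definite symmetric endomorphisms of $\lieg$. Then
$\Phi^{-1}(\cdot,\cdot)$ is a Riemannian metric on $G$ which is invariant under the right action of $\SO(2)^m$.
Hence there is a metric $g_\Phi$ on $M$ for which $G\to M$ is a Riemannian submersion. For $\Phi=\id$ it is the
product metric. The vertical space over $x$ is $\R x_1\times\dots\times\R x_m$, so the horizontal vectors are
the vectors $\Phi Y$ with
$$ Y\in E_x:=x_1^\perp\times\dots\times x_m^\perp\;. $$
The inner product of $\Phi Y$ and $\Phi Z$ in the metric of $G$ is $\Phi(Y,Z)$. For $Y,Z\in\lieg$ we denote by
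$k_\Phi(Y,Z)$ the unnormalized sectional curvature of $G$ on the pair $\Phi Y,\Phi Z$. It is a function on $M$.
By O'Neill's formula \cite{ON}, for $Y,Z\in E_x$ it is a lower bound for the unnormalized curvature of $g_\Phi$ on the
projected pair.

\begin{Prop}
\label{P:formula}
Let $Y,Z\in\lieg$ be constant. Consider the $\lieg$-valued functions $A:=\Phi Y$, $B:=\Phi Z$,
$$ V:=-[A,B]+\partial_AB-\partial_BA \qquad\text{and}\qquad S_{YZ}:=[Y,\Phi Z]+[Z,\Phi Y]+D(\Phi(Y,Z))\;, $$
where all brackets are taken pointwise in $\lieg$. Then
\begin{align}
k_\Phi(Y,Z)={}&\tfrac12\,\partial_A\partial_A\Phi(Z,Z)+\tfrac12\,\partial_B\partial_B\Phi(Y,Y)
 -\tfrac12\,(\partial_A\partial_B+\partial_B\partial_A)\Phi(Y,Z)\notag\\
&-\partial_A\g{Z}{[A,B]}+\partial_B\g{Y}{[A,B]}\notag\\
&+\tfrac14\,\Phi(S_{YZ},S_{YZ})-\tfrac14\,\Phi(S_{YY},S_{ZZ})\notag\\
&-\tfrac34\,\Phi^{-1}(V,V)+\tfrac12\,\g{[Z,A]-[Y,B]}{V}\;.
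\label{eq:formula}
\end{align}
\end{Prop}

\begin{proof}
Write $(\cdot,\cdot)$ for the metric of $G$, and let $\eta=\g{Y}{\cdot}$ and $\zeta=\g{Z}{\cdot}$ be the 1-forms
dual to the vector fields $A$ and $B$. By \eqref{eq:partial}, the commutator of these vector fields is $V$, and
$d\eta(\xi,\xi')=\g{Y}{[\xi,\xi']}$; similarly for $\zeta$. From $(\nabla_AA,\cdot)=d\eta(A,\cdot)+\frac12\,d(A,A)$ we get by
polarization $\nabla_AB+\nabla_BA=\Phi S_{YZ}$. Therefore $\nabla_AB=\frac12(\Phi S_{YZ}+V)$,
$\nabla_BA=\frac12(\Phi S_{YZ}-V)$, and
\begin{align*}
(\nabla_BB,A)&=-d\zeta(A,B)+\tfrac12\,\partial_A(B,B)\;,\\
(\nabla_AB,A)&=\partial_A(A,B)-d\eta(A,B)-\tfrac12\,\partial_B(A,A)\;,\\
(\nabla_VB,A)&=d\zeta(V,A)+(\nabla_AB,V)
 =\tfrac12\bigl(-d\zeta(A,V)+d\eta(B,V)+\partial_V(A,B)+(V,V)\bigr)\;.
\end{align*}
Inserting these expressions into
$$ k_\Phi(Y,Z)=\partial_A(\nabla_BB,A)-(\nabla_BB,\nabla_AA)-\partial_B(\nabla_AB,A)+(\nabla_AB,\nabla_BA)-(\nabla_VB,A) $$
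gives \eqref{eq:formula}.
\end{proof}

Note that at a point $x$, the terms of \eqref{eq:formula} in which $\Phi$ is not differentiated add up to the
curvature belonging to the constant endomorphism $\Phi(x)$.

For a pair $Y,Z\in\lieg$ we use throughout the notations
$$ w:=[Y,Z]\;,\quad\text{so that}\quad w_i=Y_i\times Z_i\;,\qquad\text{and}\qquad w_{ij}:=Y_i\times Z_j+Y_j\times Z_i\;. $$
These quantities, like $k_\Phi(Y,Z)$, depend only on $Y\wedge Z$. We say that the pair \emph{commutes} if $w=0$.

\begin{Prop}
\label{P:expand}
Let $\varphi$ be a smooth map from $M$ to the symmetric endomorphisms of $\lieg$, and write
$k_{\id+\eps\varphi}(Y,Z)=k_0+\eps k_1+\eps^2k_2+\eps^3k_3+O(\eps^4)$.
\begin{enumerate}
\item Suppose that $\varphi$ is constant. Put $p:=[\varphi Y,Z]$, $q:=[Y,\varphi Z]$, $s:=p+q$ and
$b:=[\varphi Y,\varphi Z]$. Then
$$ k_0=\tfrac14\,|w|^2\;,\qquad k_1=\tfrac34\,\varphi(w,w)\;,\qquad
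k_2=\g{w}{\tfrac32\,\varphi s-\tfrac32\,b-\tfrac34\,\varphi^2w}\;, $$
and if $Y,Z$ commute,
$$ k_3=\varphi(s,s)-\g{s}{b}-\varphi(p,q)-\varphi([\varphi Y,Y],[\varphi Z,Z])\;. $$
\item For general $\varphi$ we have
\begin{align*}
k_1={}&\tfrac34\,\varphi(w,w)+\tfrac32\,\g{w}{(\partial_Y\varphi)Z-(\partial_Z\varphi)Y}\\
&+\tfrac12\,\partial_Y^2\varphi(Z,Z)+\tfrac12\,\partial_Z^2\varphi(Y,Y)
-\tfrac12\,(\partial_Y\partial_Z+\partial_Z\partial_Y)\varphi(Y,Z)\;.
\end{align*}
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{For (a).} For the constant endomorphism $\Phi=\id+\eps\varphi$, Equation~\eqref{eq:formula} reads
\begin{align}
k_\Phi(Y,Z)={}&\tfrac12\,\g{2w+\eps s}{[A,B]}-\tfrac34\,\Phi^{-1}([A,B],[A,B])\notag\\
&+\tfrac14\,\eps^2\,\Phi(p-q,p-q)-\eps^2\,\Phi([\varphi Y,Y],[\varphi Z,Z])
\label{eq:constant}
\end{align}
with $[A,B]=w+\eps s+\eps^2b$. The statements follow by expanding in $\eps$. For $k_2$ one also uses
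$\g{p}{q}+\g{[\varphi Y,Y]}{[\varphi Z,Z]}=\g{w}{b}$, which is a consequence of the Jacobi identity.

\emph{For (b).} The terms without derivatives are given by (a), and the first line of \eqref{eq:formula} gives the terms with second
derivatives. Put $\gamma:=(\partial_Y\varphi)Z-(\partial_Z\varphi)Y$. To first order we have
$\g{Z}{[A,B]}=-\eps\g{w}{\varphi Z}$ and $\g{Y}{[A,B]}=-\eps\g{w}{\varphi Y}$, so the second line contributes $\g{w}{\gamma}$.
The third line is $O(\eps^2)$. The derivative terms of the fourth line contribute $\frac32\g{w}{\gamma}-\g{w}{\gamma}$.
\end{proof}

Several terms will be computed only for commuting pairs. The next statement transfers such results to arbitrary pairs.

\begin{Prop}
\label{P:divide}
Let $f(x;Y,Z)$ be a polynomial of degree $\leq4$ in $(Y,Z)$ whose coefficients depend continuously on $x\in M$. Suppose that $f$
vanishes whenever $Y,Z\in E_x$ commute. Then there is a constant $C$ so that $|f(x;Y,Z)|\leq C\,|w|$ holds for all $x\in M$ and all
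$Y,Z\in E_x$ with $|Y|,|Z|\leq2$.
\end{Prop}

\begin{proof}
With respect to oriented orthonormal bases of the planes $x_i^\perp$, we have $w_i=\delta_i\,x_i$, where
$\delta_i:=\det(Y_i,Z_i)$. Let $R$ be the real polynomial ring in the four entries of a $(2\times2)$-matrix. The
determinant $\delta\in R$ is irreducible and changes sign, so the polynomials vanishing on its real zero set $\mathcal{C}$ are
exactly the multiples of $\delta$. Choose a linear complement $R'$ of $\delta R$ in $R$. Then $R'$ injects into the functions on $\mathcal{C}$,
hence $R'^{\otimes m}$ injects into the functions on $\mathcal{C}^m$. Moreover $R'^{\otimes m}$ is a complement of the
ideal $I:=(\delta_1,\dots,\delta_m)$ in $R^{\otimes m}$. It follows that $f(x;\cdot,\cdot)\in I$.

The members of $I$ of degree $\leq4$ form a finite-dimensional vector space. The elements of a fixed basis of this space satisfy an
estimate of the desired kind, and the coordinates of $f(x;\cdot,\cdot)$ in that basis are bounded independently of $x$ and of the
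orthonormal bases chosen.
\end{proof}

\section{Coupling the factors}
\label{Se:couple}

The first step of the deformation uses the constant symmetric endomorphism $\Psi$ of $\lieg$ given by
$$ (\Psi Y)_i:=\sum_{j=1}^m\frac{Y_j}{i+j}\;. $$
Its effect on the curvature is expressed by the vector $r\in\lieg$ associated to a pair $Y,Z$ by
$$ r_i:=\sum_{j\neq i}\frac{w_{ij}}{i^2-j^2}\;. $$

\begin{Prop}
\label{P:square}
For $\varphi=\Psi$ and commuting $Y,Z$, the coefficient $k_3$ of Proposition~\ref{P:expand} is
$$ k_3=2\int_0^\infty\Bigl|\,\sum_{i=1}^m i\,\exp(-i\sigma)\,r_i\,\Bigr|^2\,d\sigma\;. $$
In particular it is a positive definite quadratic form in $r$.
\end{Prop}

(Here and everywhere else, $i$ is an index and not the imaginary unit.)

\begin{proof}
For $X\in\lieg$ we put $\widehat X(\sigma):=\sum_i\exp(-i\sigma)\,X_i\in\R^3$. Then
$$ (\Psi X)_i=\int_0^\infty\exp(-i\tau)\,\widehat X(\tau)\,d\tau\qquad\text{and}\qquad
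\Psi(X,X')=\int_0^\infty\g{\widehat X}{\widehat{X'}}\,d\sigma\;, $$
and the transform of $[\Psi X,X']$ is $\sigma\mapsto\int_0^\infty\widehat X(\tau)\times\widehat{X'}(\tau+\sigma)\,d\tau$.
With the convolution
$$ J(\sigma):=\int_0^\sigma\widehat Y(\tau)\times\widehat Z(\sigma-\tau)\,d\tau $$
we have $b_i=\int_0^\infty\exp(-i\sigma)\,J(\sigma)\,d\sigma$. Therefore
\begin{equation}
\label{eq:first-two}
\Psi(s,s)=\int_0^\infty|\widehat s\,|^2\,d\sigma\qquad\text{and}\qquad \g{s}{b}=\int_0^\infty\g{\widehat s}{J}\,d\sigma\;.
\end{equation}

To treat the remaining part $T:=\Psi(p,q)+\Psi([\Psi Y,Y],[\Psi Z,Z])$ of $k_3$, we consider the cone
$$ \Omega:=\{\,(\tau_1,\tau_2,\tau_3,\tau_4)\in[0,\infty)^4\mid\tau_1+\tau_4=\tau_2+\tau_3\,\} $$
with the measure $d\tau_1\,d\tau_2\,d\tau_3$, and its half $\Omega_+$ on which $\tau_2>\tau_1$. The cone and its measure are invariant under the
permutations $(1\,4)$, $(2\,3)$ and $(1\,2)(3\,4)$ of the coordinates. We abbreviate
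$$ [\alpha\beta|\mu\nu]:=\g{\widehat Y(\tau_\alpha)\times\widehat Z(\tau_\beta)}{\widehat Y(\tau_\mu)\times\widehat Z(\tau_\nu)}\;. $$
By Lagrange's identity,
$\g{\widehat Y(\tau_1)\times\widehat Y(\tau_2)}{\widehat Z(\tau_3)\times\widehat Z(\tau_4)}=[13|24]-[14|23]$. Substituting
$(\tau_1,\tau_2,\tau_3,\tau_4)=(\tau,\tau+\sigma,\tau',\tau'+\sigma)$, we thus find
\begin{align*}
T&=\int_{\Omega_+}\bigl([12|43]+[13|24]-[14|23]\bigr)\;,\\
\int_0^\infty|\widehat s\,|^2\,d\sigma&=\int_{\Omega_+}\bigl([12|34]+[12|43]+[21|43]+[21|34]\bigr)\;.
\end{align*}
Both $(1\,2)(3\,4)$ and $(1\,4)(2\,3)$ interchange $\Omega_+$ with the other half of $\Omega$. The first of these permutations fixes
$[13|24]$ and $[14|23]$, and the second fixes $[12|43]$. The first also carries $[21|43]+[21|34]$ into $[12|34]+[12|43]$.
Finally, $(2\,3)$ carries $[13|24]$ into $[12|34]$. Hence
$$ T=\tfrac12\int_\Omega\bigl([12|43]+[12|34]-[14|23]\bigr)\qquad\text{and}\qquad
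\int_0^\infty|\widehat s\,|^2\,d\sigma=\int_\Omega\bigl([12|34]+[12|43]\bigr)\;. $$
Because $\int_\Omega[14|23]=\int_0^\infty|J|^2\,d\sigma$, we obtain $T=\frac12\int_0^\infty(|\widehat s\,|^2-|J|^2)\,d\sigma$.
Together with \eqref{eq:first-two} this gives
$$ k_3=\tfrac12\int_0^\infty|\widehat s-J|^2\,d\sigma\;. $$
Since $Y_i\times Z_i=0$ for all $i$, the integrals defining $\widehat s$ and $J$ evaluate to
$$ \widehat s(\sigma)=\sum_{i\neq j}\frac{\exp(-i\sigma)}{i+j}\,w_{ij}\qquad\text{and}\qquad
J(\sigma)=-\sum_{i\neq j}\frac{\exp(-i\sigma)}{i-j}\,w_{ij}\;, $$
the sums running over ordered pairs. So $\widehat s-J=\sum_i2i\,\exp(-i\sigma)\,r_i$, which proves the formula. The form is definite because
the functions $\exp(-i\sigma)$ are linearly independent.
\end{proof}

\section{Locating the remaining flat subspaces}
\label{Se:locate}

The condition $\Ric_{m-1}>0$ concerns $m$ vectors at a time. We now determine for which such systems of vectors all the
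corresponding $w$ and $r$ vanish, and show that they vanish there in a non-degenerate way.

\begin{Def}
A \emph{frame} is a tuple $F=(x;Y^0,\dots,Y^{m-1})$ with $x\in M$ and linearly independent $Y^\alpha\in E_x$. For $n\in\{2,4\}$
we denote by $\FF_n$ the compact set of frames whose Gram matrix $(\g{Y^\alpha}{Y^\beta})$ has all its eigenvalues in $[1/n,n]$.
For a frame $F$ we put
$$ W^2:=\sum_{\alpha=1}^{m-1}|w(Y^0,Y^\alpha)|^2\;,\qquad \varrho^2:=\sum_{\alpha=1}^{m-1}|r(Y^0,Y^\alpha)|^2\;,\qquad
d^2:=\min_{e\in S^2}\;\sum_{\alpha=0}^{m-1}\sum_{i=1}^m|Y_i^\alpha\times e|^2 $$
with $W,\varrho,d\geq0$. We call $F$ \emph{collinear} if $d=0$.
\end{Def}

A collinear frame is a basis of the abelian subalgebra $\liea_e:=(\R e)^m$ of $\lieg$ for some $e\in S^2$, its \emph{axis}. In that case
$x_i\perp e$ holds for all $i$.

From now on, $C$ denotes large and $c$ small positive constants, whose value may change from one occurrence to the next. They do not
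depend on the frame, nor on the deformation parameters.

\begin{Prop}
\label{P:frames}
For every $F\in\FF_2$ the following holds.
\begin{enumerate}
\item $F$ has distance at most $Cd$ from a collinear frame in $\FF_4$. Consequently
$|Y_i^\alpha\times Y_j^\beta|\leq Cd$ and $|\g{x_i}{Y_j^\alpha}|\leq Cd$ hold for all indices.
\item $d^2\leq C\,(W^2+\varrho^2)$.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{For (a).} We may suppose that $d$ is small. Let $e$ realize the minimum, and put $y_i^\alpha:=\g{Y_i^\alpha}{e}$. The vectors
$(y_i^\alpha e)_i$ differ from the $Y^\alpha$ by at most $d$, so their Gram matrix has its eigenvalues in $[1/4,4]$. As the matrix $(y_i^\alpha)$ is
square, there is for each $i$ some $\alpha$ with $|y_i^\alpha|\geq c$. Now $\g{Y_i^\alpha}{x_i}=0$ implies $|\g{e}{x_i}|\leq Cd$.
We obtain the desired frame by moving each $x_i$ to the nearest point of the great circle $S^2\cap e^\perp$.

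\emph{For (b).} For $Y\in\lieg$ consider the Lax vector $L_Y(\lambda):=\sum_iY_i/(\lambda-i^2)$. By decomposition into partial fractions,
\begin{equation}
\label{eq:lax}
L_Y\times L_Z=\sum_i\frac{w_i}{(\lambda-i^2)^2}+\sum_i\frac{r_i}{\lambda-i^2}\;.
\end{equation}
Let $\PP$ be the space of real polynomials in $\lambda$ of degree $<m$. The map $Y\mapsto P_Y:=\prod_i(\lambda-i^2)\cdot L_Y$ is an
isomorphism $\lieg=\R^m\otimes\R^3\to\PP\otimes\R^3$, induced by an isomorphism $\R^m\to\PP$. We use the latter to transfer the
inner product of $\R^m$ to $\PP$. Writing $P_\alpha:=P_{Y^\alpha}$, we see from \eqref{eq:lax} that the coefficients of $P_0\times P_\alpha$
are bounded by $C\,(W+\varrho)$.

We first show that $W=\varrho=0$ implies $d=0$. Write $P_0=h_0\,P$, where $h_0$ is the greatest common divisor of the three components of
$P_0$. Because $P\times P_\alpha=0$ and the components of $P$ are coprime, we have $P_\alpha=h_\alpha P$ with polynomials $h_\alpha$ of
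degree $<m-\deg P$. These $m$ polynomials are linearly independent. Therefore $P$ is constant, which means $d=0$.

Now assume that (b) is false. Then there is a sequence of frames in $\FF_2$ with $d>0$ and $(W+\varrho)/d\to0$. After passing to a subsequence,
it converges to a frame with $W=\varrho=0$, so $d\to0$. For each member of the sequence let $e$ realize the minimum in the definition of $d$, and write
$$ P_\alpha=h_\alpha\,e+d\,\Gamma_\alpha\qquad\text{with}\quad h_\alpha\in\PP\;,\quad\Gamma_\alpha\in\PP\otimes e^\perp\;,\quad
\sum_\alpha|\Gamma_\alpha|^2=1\;. $$
As $e$ is a critical point of the function minimized, we have
\begin{equation}
\label{eq:critical}
\sum_\alpha\g{h_\alpha}{\Gamma_\alpha}_\PP=0\in e^\perp\;.
\end{equation}
We may suppose that $e$, $h_\alpha$ and $\Gamma_\alpha$ converge, and denote the limits by the same letters. The limits $h_\alpha$ form a basis of $\PP$.
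Dividing $P_0\times P_\alpha$ by $d$ and passing to the limit, we find $e\times(h_0\Gamma_\alpha-h_\alpha\Gamma_0)=0$. Hence
$\Gamma_\alpha=h_\alpha\,\Gamma$ for all $\alpha$, with the rational vector function $\Gamma:=\Gamma_0/h_0$. It follows that both $\Gamma$ and
$\lambda^{m-1}\Gamma$ are polynomials of degree $<m$, so $\Gamma$ is constant. Now \eqref{eq:critical} gives $\Gamma=0$, in contradiction to
$\sum_\alpha|\Gamma_\alpha|^2=1$.
\end{proof}

For a frame $F$ and a map $\Phi$ as in Section~\ref{Se:curv} we put
$$ K_\Phi(F):=\sum_{\alpha=1}^{m-1}k_\Phi(Y^0,Y^\alpha)\;, $$
evaluated at the base point $x$ of $F$.

\begin{Prop}
\label{P:base}
For all sufficiently small $\eps>0$ and all $F\in\FF_2$ we have
$$ K_{\id+\eps\Psi}(F)\;\geq\;\tfrac18\,W^2+c\,\eps^3d^2-C\,\eps^6\;. $$
\end{Prop}

\begin{proof}
We apply Proposition~\ref{P:expand}(a) to each pair $Y^0,Y^\alpha$. By Proposition~\ref{P:frames}(a), all brackets
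occurring in \eqref{eq:constant} are bounded by $Cd$, and \eqref{eq:constant} is quadratic in these brackets. Hence the remainder after
the term $\eps^3k_3$ is bounded by $C\eps^4d^2$. Moreover $|k_1|\leq C|w|^2$ and $|k_2|\leq C|w|\,d$. Applying Proposition~\ref{P:divide} to
the difference of $k_3$ and the quadratic form of Proposition~\ref{P:square}, we get $k_3\geq c|r|^2-C|w|$. Thus
$$ K_{\id+\eps\Psi}(F)\geq(\tfrac14-C\eps)\,W^2+c\,\eps^3\varrho^2-C\,(\eps^2d+\eps^3)\,W-C\eps^4d^2\;. $$
We have $C(\eps^2d+\eps^3)W\leq\frac1{16}W^2+C(\eps^4d^2+\eps^6)$, and $\varrho^2\geq c\,d^2-W^2$ by Proposition~\ref{P:frames}(b).
The statement follows.
\end{proof}

\section{Bending the flat tori}
\label{Se:bend}

It remains to produce positive curvature near the collinear frames. We fix vectors $U_1,\dots,U_m$ which span $\R^3$; this is
where $m\geq3$ is needed. For $x\in M$ we define an endomorphism $N$ and a symmetric endomorphism $\Theta$ of $\lieg$ by
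$$ (NY)_i:=\sum_{j\neq i}\g{U_j}{x_i}\,Y_j\qquad\text{and}\qquad
\Theta(Y,Y):=-2\sum_{i\neq j}\g{U_j}{Y_j}\,\g{(\Psi Y)_i}{x_i}\;. $$

\begin{Def}
\label{D:metric}
For small $\eps$ and $t$ we put
$$ \Phi_{\eps,t}:=(\id-tN^T)^{-1}\,(\id+\eps\Psi)\,(\id-tN)^{-1}+\eps t\,\Theta\;. $$
\end{Def}

By Taylor's formula we can write
\begin{equation}
\label{eq:taylor}
k_{\Phi_{\eps,t}}(Y,Z)=k_{\id+\eps\Psi}(Y,Z)+t\,\bigl(\ell_0+\eps\,\ell_1+\eps^2\,\ell_2(\eps)\bigr)+t^2\,\kappa(\eps,t)\;,
\end{equation}
where $\ell_0$, $\ell_1$, $\ell_2$ and $\kappa$ are smooth functions of $(x,Y,Z)\in M\times\lieg\times\lieg$ and of the parameters indicated.
We first examine these terms at the collinear frames.

\begin{Prop}
\label{P:tori}
Let $e\in S^2$ and $x\in M$ with $x_i\perp e$ for all $i$. Let $Y=(y_ie)_i$ and $Z=(z_ie)_i$ be members of $\liea_e$.
\begin{enumerate}
\item At $(x,Y,Z)$ we have $\ell_0=\ell_1=\ell_2(\eps)=0$.
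\item With $\mu_i(y):=\sum_{j\neq i}\g{U_j}{e}\,y_j$, we have at $(x,Y,Z)$
$$ \kappa(0,0)=\tfrac14\sum_{i=1}^m\bigl(y_i\,\mu_i(z)-z_i\,\mu_i(y)\bigr)^2\;. $$
\item There is $\kappa_0>0$ so that for every collinear frame in $\FF_4$, the sum of $\kappa(0,0)$ over the pairs $Y^0,Y^\alpha$ is at least $\kappa_0$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $g\in G$ lie over $x$, and consider the torus $\Sigma:=\exp(\liea_e)\,g$ with its angle coordinates $\theta_1,\dots,\theta_m$. Its tangent
space is $\liea_e$ at every point. Along $\Sigma$, the point $x_i$ depends only on $\theta_i$ and stays orthogonal to $e$.

Denote the first summand of $\Phi_{\eps,t}$ by $\Phi'$. It acts only on the first factor of $\lieg=\R^m\otimes\R^3$, so it preserves $\liea_e$ and
$\liea_e^\perp$. Because $\Phi'^{-1}=(\id-tN)(\id+\eps\Psi)^{-1}(\id-tN^T)$, the metric induced on $\Sigma$ by $\Phi'^{-1}$ has constant
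coefficients with respect to the coframe
$$ d\theta_j-t\sum_{i\neq j}\g{U_j}{x_i}\,d\theta_i\;,\qquad j=1,\dots,m\;. $$
These 1-forms are closed, and therefore this metric is flat.

\emph{For (a).} We fix $\eps$, and show that the $t$-derivative of $k_{\Phi_{\eps,t}}(Y,Z)$ vanishes at $t=0$. For $t=0$, the covariant derivative of
any constant field in $\liea_e$ along any other one is zero, by the formula $\nabla_AB=\frac12(\Phi S_{YZ}+V)$ from the proof of
Proposition~\ref{P:formula}. So $\Sigma$ is then flat and totally geodesic, and the curvature tensor vanishes whenever three of its four arguments
are tangent to $\Sigma$. Hence the variation of the vectors $\Phi_{\eps,t}Y$ and $\Phi_{\eps,t}Z$ with $t$ does not contribute to the derivative, and it suffices to consider
the curvature on a fixed pair of vectors tangent to $\Sigma$.

The second fundamental form of $\Sigma$ is $O(t)$. By the Gauss equation, the curvature on that pair therefore agrees with the intrinsic curvature
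of $\Sigma$ up to $O(t^2)$. We have
$\Phi_{\eps,t}^{-1}=\Phi'^{-1}-\eps t\,\Phi'^{-1}\Theta\Phi'^{-1}+O(t^2)$, and $\Theta$ vanishes on $\liea_e\times\liea_e$ along $\Sigma$. So the induced
metric differs from a flat one by $O(t^2)$, and its curvature is $O(t^2)$.

\emph{For (b).} Let $\eps=0$, so that $\Phi:=\Phi_{0,t}=\Phi'$. Along $\Sigma$, the fields $A$, $B$ and $V$ of Proposition~\ref{P:formula} take
their values in $\liea_e$, and all brackets in \eqref{eq:formula} vanish. The same formula, with $\liea_e$ in place of $\lieg$, computes the intrinsic curvature
of $\Sigma$, which is zero. The two expressions differ only by the $\liea_e^\perp$-components $D^\perp$ of the gradients in the third line. Thus
$$ k_\Phi(Y,Z)=\tfrac14\,\Phi\bigl(D^\perp\Phi(Y,Z),D^\perp\Phi(Y,Z)\bigr)-\tfrac14\,\Phi\bigl(D^\perp\Phi(Y,Y),D^\perp\Phi(Z,Z)\bigr)\;. $$
We have $\Phi(Y,Z)=\g{Y}{Z}+t\sum_{i\neq j}\g{U_j}{x_i}(y_iz_j+z_iy_j)+O(t^2)$. The gradient of $\g{U_j}{x_i}$ is the vector $x_i\times U_j$ in the
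$i$-th factor, and its component orthogonal to $e$ is $\g{U_j}{e}\,x_i\times e$. Hence the $i$-th component of $D^\perp\Phi(Y,Z)$ is
$t\,(y_i\mu_i(z)+z_i\mu_i(y))\,x_i\times e+O(t^2)$, and (b) follows.

\emph{For (c).} By compactness it suffices to show that the sum is never zero. Assume that it is zero for some collinear frame, and write
$Y^0=(y_ie)_i$. Since the frame spans $\liea_e$, (b) gives $y_i\,\mu_i(z)=z_i\,\mu_i(y)$ for all $z\in\R^m$ and all $i$. Taking for $z$ the $i$-th standard basis
vector, we find $\mu_i(y)=0$, and hence $y_i\,\mu_i=0$, for all $i$. Choose $i$ with $y_i\neq0$. Then $\g{U_j}{e}=0$ for all $j\neq i$. For any $l\neq i$ we now have
$0=\mu_l(y)=\g{U_i}{e}\,y_i$. So $e$ is orthogonal to all the $U_j$, which is impossible.
\end{proof}

Part (a) bounds $\ell_0$, $\ell_1$ and $\ell_2$ by $Cd$. For $\ell_2$ this will suffice, but for $\ell_0$ and $\ell_1$ we need more.

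\begin{Prop}
\label{P:mixed}
Let $F\in\FF_2$ and $(Y,Z)=(Y^0,Y^\alpha)$. Then
\begin{enumerate}
\item $|\ell_0|\leq C\,|w|\,d$\,.
\item $|\ell_1|\leq C\,(|w|+d^2)$\,.
\end{enumerate}
\end{Prop}

\begin{proof}
The $t$-derivative of $\Phi_{\eps,t}$ at $t=0$ is the sum, over the ordered pairs $i\neq j$, of the endomorphisms $u\,n+\eps\chi$, where
\begin{gather*}
u:=\g{U_j}{x_i}\;,\qquad n(Y,Z):=\g{Y_i}{Z_j}+\g{Z_i}{Y_j}\;,\\
\chi(Y,Y):=2\,u\,\g{(\Psi Y)_i}{Y_j}-2\,\g{U_j}{Y_j}\,\g{(\Psi Y)_i}{x_i}\;.
\end{gather*}
As $\ell_0+\eps\ell_1+\eps^2\ell_2$ depends linearly on this derivative, we may treat a single pair $(i,j)$. Note that $u$ and $\chi$ depend only on $x_i$, and do so linearly.
For a linear function $f$ of $x_i$ and $Y,Z\in E_x$, Equation~\eqref{eq:partial} gives $\partial_Y\partial_Zf=-\g{Y_i}{Z_i}\,f$ at $x$.

\emph{For (a).} By Proposition~\ref{P:expand}(b) and Lagrange's identity, the contribution to $\ell_0$ is
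$$ \tfrac34\,u\,n(w,w)+\tfrac32\,\bigl(\partial_Yu\cdot n(w,Z)-\partial_Zu\cdot n(w,Y)\bigr)-u\,\g{w_i}{w_{ij}}\;. $$
By Proposition~\ref{P:frames}(a) we have $|w|,|w_{ij}|\leq Cd$. As each $w_l$ is a multiple of $x_l$, the same statement shows
$|n(w,Y)|,|n(w,Z)|\leq C|w|\,d$. This proves (a).

\emph{For (b).} We first compute the contribution to $\ell_1$ for an arbitrary commuting pair $Y,Z\in E_x$. Then $Y_i$ and $Z_i$ are linearly dependent, so
without changing $Y\wedge Z$ we can arrange $Z_i=0$. Consequently $n(Z,Z)=0$ and $n(Y,Z)=\g{Y_i}{Z_j}$, the only component of $nZ$ is $(nZ)_i=Z_j$, and
$\partial_Z$ annihilates the functions of $x_i$. We put
$$ H:=(\Psi Z)_i\qquad\text{and}\qquad H':=(\Psi Z)_j\;. $$
We need the coefficient of $\eps t$ in \eqref{eq:formula} for $\Phi=\id+\eps\Psi+t\,u\,n+\eps t\,\chi$. The terms in which $\Phi$ is not differentiated are of third order in
$\Phi-\id$ by Proposition~\ref{P:expand}(a), and so contribute nothing. The other terms of the four lines contribute as follows.
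\begin{itemize}
\item The first line gives
$\frac12\,\partial_Y^2\chi(Z,Z)-\frac12\,\g{Y_i}{Z_j}\,(\partial_Y\partial_{\Psi Z}+\partial_{\Psi Z}\partial_Y)u$.
\item In the second line we may replace $[A,B]$ by $[A-Y,B-Z]$, because $w=0$. This line gives
$-\partial_Yu\cdot\g{Z}{[nY,\Psi Z]+[\Psi Y,nZ]}=-\partial_Yu\cdot\g{Y_i\times H'}{Z_j}$.
\item In the third line, all the $S$ vanish for $\eps=t=0$, and $Du$ has only an $i$-th component. Only $S_{YZ}$ contributes, and it gives
$\frac12\,\g{Y_i}{Z_j}\,\partial_{[Y,\Psi Z]}u$.
\item In the fourth line, $V$ and $[Z,A]-[Y,B]$ vanish for $\eps=t=0$. In both, the coefficient of $\eps$ is $-s$, where $s=[\Psi Y,Z]+[Y,\Psi Z]$. The
derivative term in the coefficient of $t$ in $V$ is $\partial_Yu\cdot nZ$. This line gives
$(\frac32-\frac12)\,\partial_Yu\cdot\g{s}{nZ}=\partial_Yu\cdot\g{Y_i\times H}{Z_j}$.
\end{itemize}
By \eqref{eq:partial} we have
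\begin{align*}
\tfrac12\,(\partial_Y\partial_{\Psi Z}+\partial_{\Psi Z}\partial_Y-\partial_{[Y,\Psi Z]})u&=\partial_Y\partial_{\Psi Z}u
=\g{U_j}{Y_i}\g{H}{x_i}-u\,\g{H}{Y_i}\;,\\
\tfrac12\,\partial_Y^2\chi(Z,Z)&=-|Y_i|^2\,\bigl(u\,\g{H}{Z_j}-\g{U_j}{Z_j}\g{H}{x_i}\bigr)\;.
\end{align*}
The four contributions therefore add up to
\begin{equation}
\label{eq:mixed}
-u\,\g{Y_i\times H}{Y_i\times Z_j}+\g{H}{x_i}\,\g{Y_i\times U_j}{Y_i\times Z_j}+\g{U_j}{Y_i\times x_i}\,\det(Y_i,H-H',Z_j)\;.
\end{equation}
We rewrite this so that it no longer refers to the normalization $Z_i=0$. Under that normalization $w_{il}=Y_i\times Z_l$, so the vectors
$$ v:=\sum_{l\neq i}\frac{w_{il}}{i+l}\qquad\text{and}\qquad v':=\sum_{l\neq i}\frac{w_{il}}{j+l} $$
are $Y_i\times H$ and $Y_i\times H'$. Because $Y_i\perp x_i$, we have $x_i\times v=\g{H}{x_i}\,Y_i$. Also
$(v-v')\times w_{ij}=\det(Y_i,H-H',Z_j)\,Y_i$. Thus \eqref{eq:mixed} equals
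\begin{equation}
\label{eq:mixed-inv}
-u\,\g{v}{w_{ij}}+\g{(x_i\times v)\times U_j}{w_{ij}}+\g{U_j}{((v-v')\times w_{ij})\times x_i}\;.
\end{equation}
This is a quadratic form in the $w_{il}$, and it represents the contribution to $\ell_1$ for every commuting pair in $E_x$.

For the pair $(Y^0,Y^\alpha)$, the contribution to $\ell_1$ therefore differs from \eqref{eq:mixed-inv} by at most $C|w|$, by Proposition~\ref{P:divide}.
Finally, \eqref{eq:mixed-inv} is bounded by $Cd^2$ by Proposition~\ref{P:frames}(a).
\end{proof}

\section{The result: Positive intermediate Ricci curvature on $(S^2)^m$}
\label{Se:main}

We now tie the two parameters together by $t=\eps^{5/2}$, and denote by $g_\eps$ the metric on $M$ which belongs to
$\Phi_{\eps,\eps^{5/2}}$ (see Definition~\ref{D:metric}).

\begin{Theorem}
\label{T:main}
Let $m\geq3$. For all sufficiently small $\eps>0$, the metric $g_\eps$ on $(S^2)^m$ has $\Ric_{m-1}>0$. For $\eps\to0$ these metrics converge
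in the $C^\infty$-topology to the product of the round metrics. In particular, $S^2\times S^2\times S^2$ admits metrics with $\Ric_2>0$.
\end{Theorem}

\begin{proof}
Put $\Phi:=\Phi_{\eps,\eps^{5/2}}$. The convergence is clear, because $\Phi\to\id$ in $C^\infty$.

Let $v_0,\dots,v_{m-1}\in T_xM$ be $g_\eps$-orthonormal, and let $\Phi Y^0,\dots,\Phi Y^{m-1}$ be their horizontal lifts. Then
$\Phi(Y^\alpha,Y^\beta)=\delta_{\alpha\beta}$, so for small $\eps$ the frame $F:=(x;Y^0,\dots,Y^{m-1})$ lies in $\FF_2$. By O'Neill's formula,
$$ \sum_{\alpha=1}^{m-1}\sec(v_0,v_\alpha)\;\geq\;K_\Phi(F)\;. $$
It therefore suffices to show that $K_\Phi>0$ on $\FF_2$.

We sum \eqref{eq:taylor} over the pairs $Y^0,Y^\alpha$. By Proposition~\ref{P:frames}(a), the frame $F$ lies within distance $Cd$ of a collinear frame in $\FF_4$. As $\ell_2$
and $\kappa$ are smooth, Proposition~\ref{P:tori} shows that $|\ell_2(\eps)|\leq Cd$, and that the sum of the terms $\kappa(\eps,t)$ is at least $\kappa_0-C(d+\eps)$.
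With Propositions~\ref{P:base} and~\ref{P:mixed} we obtain
\begin{align*}
K_\Phi(F)\;\geq\;{}&\tfrac18\,W^2+c\,\eps^3d^2+\kappa_0\,\eps^5\\
&-C\,\bigl(\eps^{5/2}\,W d+\eps^{7/2}\,W+\eps^{7/2}\,d^2+\eps^{9/2}\,d+\eps^6\bigr)\;.
\end{align*}
We have $C\,(\eps^{5/2}d+\eps^{7/2})\,W\leq\frac18W^2+C\,(\eps^5d^2+\eps^7)$ and $\eps^{9/2}d\leq\eps^{7/2}d^2+\eps^{11/2}$. Hence
$$ K_\Phi(F)\;\geq\;(c-C\sqrt{\eps}\,)\,\eps^3d^2+(\kappa_0-C\sqrt{\eps}\,)\,\eps^5\;. $$
For all sufficiently small $\eps>0$ this is positive, for every $F\in\FF_2$.
\end{proof}

\begin{Remarks}
\begin{enumerate}
\item The correction term $\Theta$ is needed only for Proposition~\ref{P:mixed}(b). Without it, the second summand of \eqref{eq:mixed} would be
$-\g{H}{x_i}\g{U_j}{Y_i}\g{Y_i}{Z_j}$, which is only of first order in $d$. The resulting error $\eps t\,d$ could not be absorbed by
$c\,\eps^3d^2+\kappa_0\,t^2$ for any choice of $t\neq0$.
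\item The hypothesis $m\geq3$ enters only through Proposition~\ref{P:tori}(c). For $m=2$ there is always an axis $e$ orthogonal to $U_1$ and $U_2$, and
on the corresponding torus the second-order term vanishes. So the argument does not give a new proof of the theorem of Brendle and Hung, and it does not use that theorem either.
\item For every $m\geq3$ there are commuting pairs $Y,Z\in E_x$ with $r=0$ which do not lie in any $\liea_e$. By \eqref{eq:lax} one may take
$\sum_iY_i=0$ and $Z_i=i^2\,Y_i$, so that $L_Z=\lambda L_Y$. The estimates above say nothing about the sign of the curvature on such a single plane.
In particular, no claim is made that $g_\eps$ has non-negative sectional curvature.
\end{enumerate}
\end{Remarks}

\begin{thebibliography}{99}

\bibitem{DDGR} J.~DeVito, M.~Dom\'inguez-V\'azquez, D.~Gonz\'alez-\'Alvaro, A.~Rodr\'iguez-V\'azquez,
\emph{Positive $\Ric_2$ curvature on products of spheres and their quotients via intermediate fatness}, arXiv:2410.18846.

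\bibitem{DN} J.~DeVito, E.~Nance, \emph{Almost positive curvature on an irreducible compact rank 2 symmetric space}, arXiv:1707.07590.

\bibitem{DGM} M.~Dom\'inguez-V\'azquez, D.~Gonz\'alez-\'Alvaro, L.~Mouill\'e,
\emph{Infinite families of manifolds of positive $k$th-intermediate Ricci curvature with $k$ small}, Math. Ann. \textbf{386} (2023), 1979--2014.

\bibitem{Ga} M.~Gaudin, \emph{Diagonalisation d'une classe d'hamiltoniens de spin}, J. Physique \textbf{37} (1976), 1087--1098.

\bibitem{HT} J.~Huizenga, K.~Tapp, \emph{Invariant metrics with nonnegative curvature on $\SO(4)$ and other Lie groups},
Michigan Math. J. \textbf{55} (2007), 609--630.

\bibitem{Ma} S.~V.~Manakov, \emph{Note on the integration of Euler's equations of the dynamics of an $n$-dimensional rigid body},
Funct. Anal. Appl. \textbf{10} (1976), 328--329.

\bibitem{MMM} M.~Micheli, P.~W.~Michor, D.~Mumford, \emph{Sectional curvature in terms of the cometric, with applications to the Riemannian
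manifolds of landmarks}, SIAM J. Imaging Sci. \textbf{5} (2012), 394--433.

\bibitem{Mu} M.~M\"uter, \emph{Kr\"ummungserh\"ohende Deformationen mittels Gruppenaktionen}, Dissertation, Universit\"at M\"unster, 1987.

\bibitem{ON} B.~O'Neill, \emph{The fundamental equations of a submersion}, Michigan Math. J. \textbf{13} (1966), 459--469.

\bibitem{Pu} T.~P\"uttmann, \emph{Optimal pinching constants of odd dimensional homogeneous spaces}, Invent. Math. \textbf{138} (1999), 631--684.

\bibitem{Subm} \emph{Positive sectional curvature on products of spheres with Riemannian submersions onto both factors}, preprint, arXiv:2612.08416.

\bibitem{S67} \emph{Positive sectional curvature on $S^6\times S^7$}, preprint, arXiv:2612.20058.

\bibitem{S4CP3} \emph{Positive sectional curvature on $S^4\times\mathbb{CP}^3$}, preprint, arXiv:2612.33113.

\end{thebibliography}

\end{document}
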